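\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{exam}[theorem]{Example}
\newcommand{\pal}{\partial}
\newcommand{\lm}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\C}{\mathbb C}
\newcommand{\bk}{\mathbf k}
\newcommand{\bw}{\mathbf w}
\newcommand{\bp}{\mathbf p}
\newcommand{\pf}{\noindent{\it Proof \ }}
\newcommand{\epf}{\hfill$\Box$\par\medskip}

\begin{document}

\title{Bihamiltonian PDEs, root systems and summation of the Dubrovin--Zhang hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The normal form theory of Dubrovin and Zhang produces bihamiltonian hierarchies as infinite series in the dispersion parameter. We study when such a series terminates and how to sum it when it does not. To every semisimple Poisson pencil with nonzero central invariants whose operators, or whose flows, are of finite order we attach a finite root system. An exact pencil of this kind with irreducible monodromy is the Drinfeld--Sokolov pencil of a simple Lie algebra or one explicit reciprocal transform of it. Among the indecomposable topological hierarchies only the ADE ones and their inversions consist of differential equations. For an arbitrary semisimple Frobenius manifold we construct entire tau-functions, including explicit multi-solitons, and sum every multilinear term of the equations over all genera.
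\end{abstract}

\section{Introduction}

We consider evolutionary systems in one space variable,
\begin{equation}\label{pde}
u^i_t=\sum_{j=1}^nA^i_j(u)u^j_x+\sum_{d\geq1}\epsilon^dK^i_{[d]}(u;u_x,\dots,u^{(d+1)}),\qquad i=1,\dots,n,
\end{equation}
that are Hamiltonian for two compatible Poisson operators $P_1$, $P_2$. The model is the KdV equation
\begin{equation}\label{kdv}
u_t=uu_x+\frac{\epsilon^2}{12}u_{xxx},\qquad P_1=\pal_x,\quad P_2=u\pal_x+\frac12u_x+\frac{\epsilon^2}8\pal_x^3 .
\end{equation}
Dubrovin and Zhang \cite{DZ} proposed to classify such systems up to Miura transformations, and attached a distinguished hierarchy to every semisimple Frobenius manifold. The formal side of their programme is now well understood. A semisimple pencil is determined by its dispersionless limit and by $n$ functions of one variable $c_1,\dots,c_n$, the central invariants \cite{LZ05,DLZ06}. These functions can be arbitrary \cite{CPS}. The Dubrovin--Zhang (DZ) hierarchy is polynomial in the derivatives at each order in $\epsilon$ \cite{BPS}, and it is bihamiltonian with $c_i=1/24$ \cite{LWZ}.

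The outcome of this theory is a list of infinite series, whereas (\ref{kdv}) is a differential equation. Two questions remain, both going back to the concluding section of \cite{DZ}.
\begin{enumerate}
\item For which data can the series (\ref{pde}) be made to terminate?
\item Can the DZ hierarchy of an arbitrary semisimple Frobenius manifold be summed over all genera in terms of its Riemann--Hilbert data?
\end{enumerate}
On the first question, it was suggested in \cite{DZ}, in view of \cite{H}, that the DZ hierarchies polynomial also in $u$ are of ADE type. The Drinfeld--Sokolov hierarchies \cite{DS} were placed in the classification in \cite{DLZ08}. We know of no converse that allows arbitrary dependence on $u$ and arbitrary Miura transformations. On the second question, closed descriptions were found for particular manifolds, such as the simple singularities \cite{G03,FGM} and ${\bf CP}^1$ \cite{CDZ}.

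To explain our answer we return to KdV. On a constant background the operator $P_2-\lm P_1$ annihilates $e^{kx/\epsilon}$ for $k=0$ and for $k=\pm\sqrt{8(\lm-u)}$. The two nonzero wave numbers are flat coordinates of the metric of this operator, and they form the root system $A_1$. Our first result says that this is a general phenomenon. It needs neither homogeneity nor a tau-structure.

\medskip\noindent{\bf Theorem A.} {\it Let a semisimple Poisson pencil have nonvanishing central invariants. If its operators or its flows are of finite order, then its $\lm$-dependent wave numbers form a finite reduced crystallographic root system. The squared lengths of the roots are the branches of the algebraic functions $1/(12c_i(\lm))$.}
\medskip

The pencils that carry tau-structures in \cite{DZ,DLZ18} are exact. For exact pencils the root system determines the equations.

\medskip\noindent{\bf Theorem B.} {\it For an exact semisimple pencil with nonzero central invariants and irreducible monodromy the following are equivalent:

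(a) the pencil is Miura equivalent to a pencil of finite order;

(b) its hierarchy is Miura equivalent to a hierarchy of finite order;

(c) up to constant rescalings, the pencil is Miura equivalent to the Drinfeld--Sokolov pencil of a simple Lie algebra of rank $n$ or, for $n\geq2$, to the reciprocal transform of that pencil by its Virasoro density.}
\medskip

Thus the whole Killing--Cartan list comes out of the requirement that the equations be differential. For DZ hierarchies with indecomposable Stokes matrix we deduce that exactly the ADE orbit spaces and their inversions give differential equations (Theorem \ref{ade}).

The other DZ hierarchies can nevertheless be summed and solved. The data are solutions $\Pi^{(q)}_i(\lm)$ of the Fuchsian systems of the Frobenius manifold.

\medskip\noindent{\bf Theorem C.} {\it Near every point with distinct canonical coordinates, the DZ hierarchy of a semisimple Frobenius manifold has entire tau-functions parametrized by $n$ KdV tau-functions of the Segal--Wilson class. Among them are the multi-solitons
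$$
\tau=\sum_{I\subset\{1,\dots,N\}}\ \prod_{a\in I}\gamma_ae^{\xi_a({\bf t})/\epsilon}\prod_{a<b\in I}A_{ab},
$$
with $\xi_a$ and $A_{ab}$ given by (\ref{xi}) and (\ref{phase}). For every $N$, the genus expansion of the $N$-linear part of the equations converges on the waves $e^{k_1x/\epsilon},\dots,e^{k_Nx/\epsilon}$ with $\sum|k_a|<\rho$, where $\rho>0$ does not depend on $N$. Its sum is given by the finite formula (\ref{sum}).}
\medskip

Theorem C concerns the equations and a class of their exact solutions. We do not claim summability of the genus expansion of the Gromov--Witten potential itself.

The proof of Theorem A computes in two ways how one small wave shifts the phase of another. The Poisson pencil shows that the shift has a pole whenever the two wave numbers are not orthogonal. For a differential equation a pole can only come from a three-wave resonance, that is, from a relation $\gamma=\beta\pm\al$ between wave numbers. The use of resonances as a test of integrability is due to Zakharov and Schulman \cite{ZS}. Theorem C rests on Givental's formula \cite{G01}. The phase factors $A_{ab}$ are known from the conjugation of vertex operators \cite{G03,FGM,M}. What we add is that Givental's operator carries arbitrary KdV solutions to solutions of the DZ equations, and that it converges.

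\section{Small waves of a bihamiltonian hierarchy}

\subsection{Brief summary of semisimple pencils}

All coefficients are holomorphic on a small polydisc $M\subset\C^n$, which we shrink when convenient. A {\it differential series} is a formal sum of differential polynomials of increasing degrees, where $\deg\pal_x^mu=m$. The degree determines the power of $\epsilon$, so we put $\epsilon=1$. An operator or a flow has {\it finite order} if its series terminates.

Let $P_\lm=P_2-\lm P_1$ be a Poisson pencil whose leading term is of hydrodynamic type, with contravariant metric $g_\lm=g_2-\lm g_1$. It is {\it semisimple} if there are coordinates $u_1,\dots,u_n$ with pairwise distinct values in which
$$
g_\lm={\rm diag}\big((u_i-\lm)f^i(u)\big),\qquad f^i\neq0 .
$$
For fixed $\lm$ we call a function {\it flat} if its differential is parallel for $g_\lm$. The pairing of flat functions
$$
(\al,\beta):=-g_\lm(d\al,d\beta)
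$$
does not depend on $u$. The only Christoffel symbols singular along $u_i=\lm$ are the $\Gamma^j_{ii}$. Their poles are simple, and $\Gamma^i_{ii}$ has residue $-1/2$. Hence $n-1$ flat coordinates are holomorphic there and the last one is $\sqrt{\lm-u_i}$ times a unit. The local monodromy is the orthogonal reflection in this last coordinate.

The {\it symbol} $Q(k)$ of an operator $Q$ is obtained by setting the derivatives of $u$ to zero and replacing $\pal_x$ by $k$. We write $X'$ for the linearization of $X$. Skew-symmetry gives $P_\lm(-k)^T=-P_\lm(k)$. So the eigenvalues of
$$
N(k)=P_2(k)P_1(k)^{-1}={\rm diag}(u_1,\dots,u_n)+O(k)
$$
are even series,
\begin{equation}\label{ci}
\lm_i(u,k)=u_i+3c_if^ik^2+O(k^4).
\end{equation}
This defines the central invariants \cite{DLZ08}. We use the following theorem of \cite{LZ05,DLZ06}: $c_i$ depends only on $u_i$, and two pencils with the same leading term are Miura equivalent if and only if their central invariants agree. From now on no $c_i$ vanishes.

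The hierarchy of the pencil \cite{DZ} consists of the flows
$$
X_{\beta,q}=P_1\delta H_{\beta,q}=P_2\delta H_{\beta,q-1},\qquad\beta=1,\dots,n,\quad q\geq0 .
$$
Here $P_1\delta H_{\beta,-1}=0$, and the leading densities $v_\beta$ of the $H_{\beta,-1}$ are flat coordinates of $g_1$. Let $\mathcal X$ be the span of the $2n$ flows with $q=0,1$. Only these will be used.

\subsection{WKB solutions and the dispersion relation}

Fix $i$ and put $\lm=u_i+\zeta^2/2$. We work over $\mathcal O(M)((\zeta))$ and always differentiate in $u$ and $x$ at fixed $\lm$. Inverting (\ref{ci}) gives the {\it wave number}
$$
k_i(u,\lm)=\frac{\zeta}{\sqrt{6c_if^i}}+O(\zeta^3),
$$
which is odd in $\zeta$.

\begin{lemma}\label{wkb}
There are unique differential series $\bk=k_i+\dots$ and $\chi=(\chi_1,\dots,\chi_n)^T$ with $\chi_i=1$ such that $P_\lm\big(\chi\,e^{\int\bk\,dx}\big)=0$. If a flow $u_t=X$ preserves $P_\lm$, then $\pal_t\bk=\pal_x\bw$ for a differential series $\bw$ such that $\psi=\chi\exp\int(\bk\,dx+\bw\,dt)$ satisfies
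\begin{equation}\label{adj}
\psi_t+X'^\dagger\psi=0 .
\end{equation}
\end{lemma}

\pf Let a hat denote the substitution $\pal_x\mapsto\pal_x+\bk$. Since $k_i=O(\zeta)$, each homogeneous component of $\hat P_\lm\chi$ is a $\zeta$-adically convergent sum. In degree zero we must solve $P_\lm(k_i)\chi^{[0]}=0$. The matrix $P_\lm(k_i)/k_i$ is degenerate and equals ${\rm diag}((u_j-u_i)f^j)$ at $\zeta=0$. So there is a unique normalized solution $\chi^{[0]}=du_i+O(\zeta)$. In degree $d>0$ we get
$$
P_\lm(k_i)\chi^{[d]}+\bk^{[d]}\,\pal_kP_\lm(k_i)\chi^{[0]}=\mbox{known terms}.
$$
This is a linear system for $\bk^{[d]}$ and the $\chi^{[d]}_j$, $j\neq i$. Its determinant is $\pal_k\det P_\lm(k_i)$, which is invertible. This proves the first statement.

Linearize the equation $\hat P_\lm\chi=0$ in the pair $(\chi,\bk)$. For every differential series $b$ the pair $(b\chi,-b_x)$ solves the linearized equation. By the induction just used, a solution whose first entry has zero $i$-th component vanishes. So there are no other solutions. Now differentiate $\hat P_\lm\chi=0$ in $t$ and use $\pal_tP_\lm=X'P_\lm+P_\lm X'^\dagger$. We find that $(\chi_t+\widehat{X'^\dagger}\chi,\ \bk_t)$ solves the linearized equation. Hence it equals $(-\bw\chi,\ \bw_x)$ for some $\bw$.\epf

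A {\it wave} is a pair $a=(i,k_a)$ with $k_a$ a formal variable, and $-a=(i,-k_a)$. We use $k_a=k_i$ as a parameter in place of $\zeta$, write $dk_a$ for $dk_i$, and put
$$
\lm_a=\lm_i(u,k_a),\quad y_a=g_{\lm_a}(dk_a,\cdot\,),\quad\ell_{-a}=\chi^{[0]T},\quad r_a=P_1(k_a)\ell_{-a}^T .
$$
These four quantities are power series in $k_a$, and $y_a\neq0$. We have
\begin{equation}\label{lr}
\ell_aP_{\lm_a}(k_a)=0,\qquad r_{-a}^T=-\ell_aP_1(k_a),\qquad\ell_ar_a=f^ik_a+O(k_a^2)\neq0 .
\end{equation}
For a constant covector $\varphi$ let $L^\lm_\varphi=(P_\lm\varphi)'$.

\begin{cor}\label{disp}
1) The functional $K=\int\bk\,dx$ is a Casimir of $P_\lm$. The function $k_i$ is flat, and
\begin{equation}\label{norm}
(k_i,k_i)=\frac1{12\,c_i(\lm)}.
\end{equation}
2) One has $\ell_aL^{\lm_a}_\varphi(k_a)=y_a(\varphi)\,\ell_a$.

\noindent 3) For $X\in\mathcal X$, the vectors $\ell_a$ and $r_a$ are left and right eigenvectors of $X'(k_a)$ with the same eigenvalue $\omega_a$, which is odd in $k_a$. For $X_{\beta,0}$ and $X_{\beta,1}$ this frequency is respectively
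\begin{equation}\label{freq}
y_a(dv_\beta),\qquad\lm_ay_a(dv_\beta)+y_a(dh_{\beta,0}),
\end{equation}
where $h_{\beta,0}$ is the leading density of $H_{\beta,0}$.
\end{cor}

\pf Apply Lemma \ref{wkb} to $X=P_\lm\varphi$, where the components of $\varphi(x)$ are new differential indeterminates. This flow preserves $P_\lm$ by the Jacobi identity. Thus $\delta K\cdot P_\lm\varphi$ is a total derivative for all $\varphi$, which means $P_\lm\delta K=0$. The leading term of this equation says that $k_i$ is flat. The left side of (\ref{norm}) is then independent of $u$, and at $\zeta=0$ it equals $1/(12c_i(u_i))$. This proves 1).

The coefficient of $\varphi_x$ in the degree one part of $\bk_t=\bw_x$ gives $\bw^{[0]}=g_\lm(dk_i,\varphi)$. The degree zero part of (\ref{adj}) reads $L^\lm_\varphi(-k_i)^T\chi^{[0]}=-\bw^{[0]}\chi^{[0]}$. Changing the sign of $\zeta$ gives 2).

If $X=P_\lm\delta H$ and $h$ is the leading density of $H$, then
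$$
X'(k)=L^\lm_{dh}(k)+P_\lm(k)(\delta H)'(k).
$$
So $\ell_aX'(k_a)=y_a(dh)\ell_a$. Now use $X_{\beta,0}=P_\lm\delta H_{\beta,-1}$ and $X_{\beta,1}=P_\lm\delta(H_{\beta,0}+\lm H_{\beta,-1})$. The statement on $r_a$ follows from $X'(k)P_1(k)=-P_1(k)X'(-k)^T$.\epf

At a fixed point $u$, as $X$ runs over $\mathcal X$, the frequency runs over all linear forms in the pair of vectors $(y_a,\lm_ay_a)$. We write $V_a=d\omega_a/dk_a$ for the group velocity.

\subsection{Interaction of two waves}

Fix $u\in M$, a flow $X\in\mathcal X$ and two waves $a=(i,k_a)$, $b=(j,k_b)$. We work over the field $\mathbb L=\C((k_b))((k_a))$. Let $\sigma^2=\sigma'^2=0$ and
\begin{equation}\label{bg}
U=u+\sigma r_ae^{\vartheta}+\sigma'r_{-a}e^{-\vartheta},\qquad\vartheta=k_ax+\omega_at .
\end{equation}

\begin{lemma}\label{shift}
The loop (\ref{bg}) solves $U_t=X$. On this background the equations $P_{\lm_b}\psi=0$ and (\ref{adj}) have a common solution
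\begin{equation}\label{floq}
\psi=e^{(k_b+\sigma\sigma'\kappa)x+(\omega_b+\sigma\sigma'\varpi)t}\left(\ell_{-b}^T+\sigma\chi_+e^{\vartheta}+\sigma'\chi_-e^{-\vartheta}+\sigma\sigma'\chi_*\right)
\end{equation}
with coefficients in $\mathbb L$, where
\begin{equation}\label{kappa}
\kappa=\frac{y_a(dk_b)}{\lm_a-\lm_b}\,\ell_ar_a+dk_b(m),\qquad\varpi=V_a\,\kappa+dk_b(m').
\end{equation}
The vectors $m,m'\in T_uM[[k_a]]$ do not depend on $b$.
\end{lemma}

\pf Take another wave $a'=(i,k_{a'})$. For a differential series $F$, let $F^{(2)}$ be the coefficient of $\sigma\sigma'e^{(k_a+k_{a'})x}$ in its value on $u+\sigma r_ae^{k_ax}+\sigma'r_{a'}e^{k_{a'}x}$. Every conservation law $\pal_tF=\pal_xG$ gives
\begin{equation}\label{cons}
(\omega_a+\omega_{a'})F^{(2)}+F'(k_a+k_{a'})X^{(2)}=(k_a+k_{a'})G^{(2)} .
\end{equation}
Apply this to the densities of the $H_{\beta,-1}$ at $a'=-a$. We get $dv_\beta(X^{(2)})=0$ for all $\beta$. So $X^{(2)}$ vanishes at $a'=-a$, and (\ref{bg}) is a solution. Let $m'$ be the value of $X^{(2)}/(k_a+k_{a'})$ at $a'=-a$.

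Now take $\bk$, $\bw$, $\chi$, $K$ for the wave $b$ and substitute (\ref{bg}) into the solution of Lemma \ref{wkb}. This gives (\ref{floq}), with $\kappa=\bk^{(2)}$ and $\varpi=\bw^{(2)}$ taken at $a'=-a$. Divide (\ref{cons}), written for $\bk$ and $\bw$, by $k_a+k_{a'}$ and set $a'=-a$. The second formula of (\ref{kappa}) follows.

The coefficient $\kappa$ is the second variation $r_{-a}^T(\delta K)'(k_a)r_a$. Linearizing $P_{\lm_b}\delta K=0$ gives
$$
P_{\lm_b}(k_a)(\delta K)'(k_a)+L^{\lm_b}_\varphi(k_a)=0,\qquad\varphi=dk_b .
$$
Write $P_{\lm_b}=P_{\lm_a}+(\lm_a-\lm_b)P_1$, and multiply by $\ell_a$ on the left and by $r_a$ on the right. By (\ref{lr}) and Corollary \ref{disp},
$$
-(\lm_a-\lm_b)\kappa+y_a(\varphi)\,\ell_ar_a+(\lm_a-\lm_b)\,\ell_a(P_1\varphi)'(k_a)r_a=0 .
$$
The expression $\ell_a(P_1\varphi)'(k_a)r_a$ is linear in $\varphi$, and we write it as $\varphi(m)$.\epf

\begin{exam}
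{\rm For KdV we have $\ell_a=1$, $r_a=k_a$, $y_a=k_a/2$, $dk_b=-4/k_b$, $m=0$ and $m'=-k_a^2$. Thus $\kappa=-16k_a^2/\big(k_b(k_a^2-k_b^2)\big)$, in agreement with second order perturbation theory for Hill's equation. Also $\varpi-V_b\kappa=0$.}
\end{exam}

\section{Pencils and hierarchies of finite order}

In Sections 3.1 and 3.2 we assume that either $P_1$ and $P_2$, or all flows in $\mathcal X$, are of finite order.

\subsection{The spectral curve and its reflections}

In both cases $N(k)$ is rational in $k$. In the first case this is clear. In the second case (\ref{freq}) gives
$$
X_{\beta,1}'(k)=N(k)X_{\beta,0}'(k)+\sum_\gamma\frac{\pal h_{\beta,0}}{\pal v_\gamma}X_{\gamma,0}'(k),
$$
and a generic combination of the $X'_{\beta,0}(k)$ is invertible because $y_a\neq0$.

{\bf Definition.} The {\it spectral curve} $\Sigma_u$ is the compact Riemann surface of the equation $\det(N(k)-\lm)=0$ over the $k$-line. It may be disconnected. For generic $(u,\lm)$, the {\it roots} of the pencil are the solutions $k=\al(u,\lm)$ of this equation, regarded as germs of functions of $u$. We denote their finite set by $\Phi$.

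The following observation will be used repeatedly:
\begin{equation}\label{deg}
\mbox{$k$ has degree $n$ on $\Sigma_u$, and its zeros are the points $(0,u_1),\dots,(0,u_n)$.}
\end{equation}
Near these points $\Sigma_u$ is given by (\ref{ci}). Every component contains one of them, so every root is an analytic continuation in $\lm$ of some $k_i$. In particular roots are flat functions and have nonzero length. The quantities $dk_a$, $y_a$, $\omega_a$, $V_a$, $\ell_{\pm a}$ extend to rational functions on $\Sigma_u$. Indeed, $dk_a$ is found by implicit differentiation and $\ell_a$ is a normalized eigenvector of $N(k_a)$. By (\ref{norm}) the $c_i$ are algebraic functions.

\begin{lemma}\label{refl}
1) The set $\Phi$ is stable under the reflections
$$
s_\al(\beta)=\beta-2\frac{(\al,\beta)}{(\al,\al)}\al,\qquad\al\in\Phi .
$$
These reflections belong to the monodromy group of $\lm:\Sigma_u\to\mathbb P^1$.

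\noindent 2) The group $W$ that they generate has no nonzero invariants in the span of $\Phi$, and the pairing is nondegenerate on this span.

\noindent 3) The only roots proportional to $\al$ are $\pm\al$.
\end{lemma}

\pf Work near a generic point of the hypersurface $\lm=u_i$. Moving $\lm$ around $u_i$ is homotopic to moving $u_i$ around $\lm$. The first loop permutes the roots. The second acts on flat functions as $s_{k_i}$. This proves 1) for $\al=k_i$, and the general case follows by analytic continuation.

The group $W$ permutes a finite spanning set, so it acts on the span as a finite group. The $W$-average of each root is zero, so there are no invariants. The kernel of the pairing consists of invariants. This proves 2).

Let $\beta=c\,k_i$. The factor $c$ is a ratio of pairings, so it is an algebraic function of $\lm$ alone. For generic $u$ it is finite at $\lm=u_i$. Then $\beta\to0$ as $\lm\to u_i$. The only roots with this property are $\pm k_i$.\epf

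\subsection{From resonances to root systems}

\begin{lemma}\label{closure}
If $\al,\beta\in\Phi$ are neither proportional nor orthogonal, then $\beta+\al$ or $\beta-\al$ is a root.
\end{lemma}

\pf Fix a generic $u$. By analytic continuation we may assume $\al=k_i$. Let $\mathbb F$ be the algebraic closure of $\C((k_a))$. The pair $\al,\beta$ defines two $\mathbb F$-points $a$, $b_0$ of $\Sigma_u$ with $\lm_{b_0}=\lm_a$. Let $\Sigma'$ be the component containing $b_0$, and choose $j$ with $(0,u_j)\in\Sigma'$. Since $\lm_a\notin\C$, every nonzero function in $\C(\Sigma')$ is finite and nonzero at $b_0$.

Expansion at $(0,u_j)$ embeds $\C(\Sigma')\otimes\C((k_a))$ into $\mathbb L$. So (\ref{kappa}) exhibits $\kappa$ and $\varpi$ as rational functions of $b\in\Sigma'$ defined over $\C((k_a))$. At $b=b_0$ we have $y_a(dk_b)=-(\al,\beta)\neq0$. Hence
\begin{equation}\label{pole}
\kappa\mbox{ has a pole at }b_0 .
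\end{equation}

Suppose that neither of $\beta\pm\al$ is a root, and put $k_\pm=k_{b_0}\pm k_a$. The functions $\beta\pm\al$ depend on $\lm$, for otherwise they would be $W$-invariant. So $k_\pm\notin\C$. The matrices $N(k_\pm)$ are therefore defined, and by assumption $\lm_a$ is not an eigenvalue of either.

{\it Case 1: the pencil is of finite order.} Substitute (\ref{floq}) into $P_{\lm_b}\psi=0$. The coefficients of $\sigma$, $\sigma'$ and $\sigma\sigma'$ have the form
$$
P_{\lm_b}(k_b\pm k_a)\chi_\pm=Q_\pm\ell_{-b}^T,
$$
$$
P_{\lm_b}(k_b)\chi_*+\kappa\,\pal_kP_{\lm_b}(k_b)\ell_{-b}^T=Q_0\ell_{-b}^T+Q_+'\chi_++Q_-'\chi_- .
$$
Because the order is finite, the matrices $Q_0$, $Q_\pm$, $Q'_\pm$ are polynomials in $k_b$, $\lm_b$ over $\C[[k_a]]$. The matrices $P_{\lm_a}(k_\pm)=(N(k_\pm)-\lm_a)P_1(k_\pm)$ are invertible. So $\chi_\pm$ are rational in $b$ and regular at $b_0$. Multiply the last equation by $\ell_b$. This removes $\chi_*$. The coefficient of $\kappa$ becomes a nonzero element of $\C(\Sigma')$, because $k_b$ is a simple zero of $\det P_{\lm_b}$. Thus $\kappa$ is regular at $b_0$, contradicting (\ref{pole}).

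{\it Case 2: the flows are of finite order.} We claim that for generic $X\in\mathcal X$
\begin{equation}\label{gen}
\omega_{b_0}\pm\omega_a\mbox{ is not an eigenvalue of }X'(k_\pm),\qquad V_a\neq V_{b_0} .
\end{equation}
These are finitely many conditions, each asking that a linear form in $X$ be nonzero. So it suffices to check that none of the forms vanishes identically. The joint eigenvalues of $\mathcal X$ at $k_\pm$ are pairs $(y,\lm'y)$ with $\lm'$ an eigenvalue of $N(k_\pm)$. They differ from $\big(y_{b_0}\pm y_a,\ \lm_a(y_{b_0}\pm y_a)\big)$, since $\lm'\neq\lm_a$ and $y_{b_0}\pm y_a\neq0$. Next suppose $V_a=V_{b_0}$ for all $X$. Denoting $d/d\lm$ by a dot, we would have
$$
\frac{\dot y_a}{\dot k_a}=\frac{\dot y_{b_0}}{\dot k_{b_0}},\qquad\frac{y_a+\lm_a\dot y_a}{\dot k_a}=\frac{y_{b_0}+\lm_a\dot y_{b_0}}{\dot k_{b_0}} .
$$
Then $d\al$ and $d\beta$ are proportional. By Lemma \ref{refl}, 2), so are $\al$ and $\beta$. This proves the claim.

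Take $X$ as in (\ref{gen}) and substitute (\ref{floq}) into (\ref{adj}). We get
$$
\big(\omega_b\pm\omega_a+X'(-k_b\mp k_a)^T\big)\chi_\pm=Q_\pm\ell_{-b}^T,
$$
$$
\big(\omega_b+X'(-k_b)^T\big)\chi_*+\big(\varpi-\kappa\,(\pal_kX')(-k_b)^T\big)\ell_{-b}^T=Q_0\ell_{-b}^T+Q_+'\chi_++Q_-'\chi_-
$$
with new matrices $Q_0$, $Q_\pm$, $Q'_\pm$ that are polynomial in $k_b$. The spectrum of $X'(-k)$ is minus that of $X'(k)$. So by (\ref{gen}) the vectors $\chi_\pm$ are again regular at $b_0$. Contract the last equation with a rational right eigenvector of $N(-k_b)$ for the eigenvalue $\lm_b$. This removes $\chi_*$ and shows that $\varpi-V_b\kappa$ is regular at $b_0$. But by (\ref{kappa})
$$
\varpi-V_b\kappa=(V_a-V_b)\kappa+dk_b(m'),
$$
and this has a pole at $b_0$ by (\ref{pole}) and (\ref{gen}).\epf

\begin{theorem}\label{roots}
The set $\Phi$ is a reduced crystallographic root system.
\end{theorem}

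\pf By Lemma \ref{refl} it remains to show that $2(\al,\beta)/(\al,\al)\in\mathbb Z$. We may assume that $\al$, $\beta$ are neither proportional nor orthogonal. Consider the roots in the plane that they span. As in Lemma \ref{refl}, the pairing is nondegenerate on this plane. The reflections generate a finite subgroup of $O(2,\C)$, which is dihedral of order $2m$ with $m\geq3$. In a suitable orthonormal basis the roots are $\pm\rho_j\varepsilon_j$, where $\varepsilon_j$ is the real unit vector of argument $j\pi/m$. The factor $\rho_j\in\C^*$ depends only on the parity of $j$, and is independent of $j$ when $m$ is odd.

By Lemma \ref{closure} one of $\rho_0\varepsilon_0\pm\rho_1\varepsilon_1$ is a multiple of a real vector. So $\rho_1/\rho_0$ is real, and we may assume $\rho_0=1\leq\rho_1=\rho$. Apply Lemma \ref{closure} to $\varepsilon_0$ and $\rho\varepsilon_j$, where $j$ is odd and $\cos(j\pi/m)\neq0$. All squared lengths are $1$ or $\rho^2$, so
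$$
2|\cos(j\pi/m)|\in\{\rho,\ 1/\rho\}.
$$
For $j=1$ this gives $\rho=2\cos(\pi/m)$. If $m$ is odd, then $\rho=1$ and $m=3$. If $m\geq8$ is even, then $j=3$ gives $4\cos(\pi/m)\cos(3\pi/m)=1$, while the left side is at least $\sqrt2$. The remaining values $m=3,4,6$ give $A_2$, $B_2$, $G_2$.\epf

Together with (\ref{norm}) this proves Theorem A.

\subsection{Example: Drinfeld--Sokolov pencils and their inversions}

Let $\mathfrak g$ be a simple Lie algebra of rank $n$ with an invariant form, and let $\mathfrak h$ be a Cartan subalgebra. Let $I_1,\dots,I_n$ be basic invariants of the Weyl group. Their degrees satisfy $2=d_1\leq\dots\leq d_{n-1}<d_n=h$, where $h$ is the Coxeter number, and the number of roots is $nh$. We recall the following facts about the Drinfeld--Sokolov pencil in the fields $w_1,\dots,w_n$ \cite{DS,DLZ08}.
\begin{itemize}
\item The operators $P_2$ and $P_1=\pal P_2/\pal w_n$ and all the Hamiltonians are of finite order.
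\item The leading term is the semisimple pencil $g^W_\lm$ of the orbit space. Its flat coordinates are the coordinates of the point $\bp(w,\lm)\in\mathfrak h$ defined by
\begin{equation}\label{cox}
I_j(\bp)=w_j-\lm\delta_{jn}.
\end{equation}
The central invariants are constants inversely proportional to $(\al_i,\al_i)$, where $\al_i$ is the root that vanishes on $\bp$ at $\lm=u_i$.
\item A constant multiple $T$ of $w_1$ is a Virasoro density. That is, for any function $E(x)$ the vector $P_2(E\,dT)$ equals $Ew_x$ plus terms containing derivatives of $E$, and its $T$-component is $T_xE+2TE_x+cE_{xxx}$ with $c$ constant.
\end{itemize}

\begin{lemma}\label{inv}
For $n\geq2$ the substitution $d\tilde x=T\,dx$ transforms the Drinfeld--Sokolov pencil into a local pencil of finite order. The new pencil has the metric $T^2g^W_\lm$ and the same central invariants. Its hierarchy is of finite order.
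\end{lemma}

\pf Write a local functional as $F=\int\tilde f(w,\varrho^{-1}w_x,\dots)\varrho\,dx$ with $\varrho=T$. Then
$$
\delta F=\varphi_F+E_F\,dT,\qquad\varphi_F=T\,\tilde\delta F,\quad E_F=\frac{\delta F}{\delta\varrho},
$$
where $\tilde\delta$ is the variational derivative in the variable $\tilde x$. Invariance under reparametrizations of $x$ gives $\varphi_F\cdot w_x=T\pal_xE_F$. So the derivatives of $E_F$ are local expressions in $\tilde\delta F$, and only the terms of $\int\delta F\cdot P_2\delta G\,dx$ with an undifferentiated $E$ need attention. One of them is $c\int E_F\,\pal_x^3E_G$, which becomes local after integration by parts. The others add up to
\begin{multline*}
\int\big(E_G\,\varphi_F\cdot w_x-E_F\,\varphi_G\cdot w_x\big)+\int E_F\big(T_xE_G+2T\pal_xE_G\big)\\
=\int T(E_G\pal_xE_F-E_F\pal_xE_G)+\int T(E_F\pal_xE_G-E_G\pal_xE_F)=0 .
\end{multline*}
The vector $P_1(E\,dT)$ contains only derivatives of $E$, and its $T$-component is zero for $n\geq2$. So both brackets are given by skew-symmetric operators $\tilde P_1$, $\tilde P_2$ of finite order. A local trivector is determined by its values on local functionals, and a vector field is determined up to a constant multiple of the translation \cite{LZ11}. In particular $\tilde P_\lm$ is Poisson.

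On a constant background the terms with $\pal_xE_F$ disappear, and $\tilde P_\lm(k)=T\,P_\lm(Tk)$. This gives the metric. By (\ref{ci}) the central invariants are unchanged.

Let $K(\lm)$ be a Casimir of $P_\lm$ whose leading density is a coordinate of $\bp$, expanded at $\lm=\infty$. Then $\tilde P_\lm\tilde\delta K$ is a constant multiple of $w_{\tilde x}$. The new leading density is a coordinate of $\bp/T$. Since $T$ is a multiple of $(\bp,\bp)$, this is a flat function for $T^2g^W_\lm$. Hence the constant is zero. So these $K(\lm)$ form a basis of Casimirs of $\tilde P_\lm$. Every Hamiltonian of the new hierarchy is a finite linear combination of their coefficients, and these are of finite order.\epf

We call this pencil the {\it inversion} of the Drinfeld--Sokolov pencil. Its leading term belongs to the Frobenius manifold obtained from the orbit space by the inversion symmetry of WDVV \cite[Appendix B]{D96}. The link between that symmetry and reciprocal transformations was found in \cite{LXZ}.

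\subsection{From root systems to Drinfeld--Sokolov pencils}

Put $e=\sum\pal/\pal u_i$. We call a semisimple pencil {\it exact} if $e(f^i)=0$ for all $i$ and its central invariants are constant. For the relation to exactness in the sense of Lie derivatives see \cite{FL}. A {\it period} of an exact pencil is a flat function annihilated by $\pal_\lm+e$. For fixed $u$, the periods and their differentials satisfy a linear system in $\lm$ whose finite singular points are $u_1,\dots,u_n$. Periods are bounded near these points.

The wave number $k_i$ is a period. Indeed, $(\pal_\lm+e)k_i$ is flat and odd in $\zeta$, so it is a multiple of $k_i$. It is also orthogonal to $k_i$, because $(k_i,k_i)$ is constant. Continue $k_1,\dots,k_n$ to a common base point along nonintersecting paths. The {\it monodromy} of the pencil is the representation on the differentials of periods generated by the reflections $s_{k_i}$.

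\medskip\noindent{\it Proof of Theorem B.} The implications from (c) to (a) and (b) were obtained in Section 3.3. Assume (a) or (b).

The span of $dk_1,\dots,dk_n$ is invariant under monodromy, so these differentials are linearly independent. Every root is a continuation of some $k_i$. By Theorem \ref{roots}, $\Phi$ is the root system of a simple Lie algebra $\mathfrak g$ of rank $n$, and the monodromy group is its Weyl group $W$. The values of the roots define a multivalued map $p(u,\lm)$ to $\mathfrak h$, and
\begin{equation}\label{metric}
(dp,dp)=\sum_i\frac{du_i^2}{(\lm-u_i)f^i}.
\end{equation}

We first find the growth of $p$. Expand $p=\sum p_\nu\lm^\nu$ in a Puiseux series at infinity. The monodromy at infinity is a product of $n$ reflections in linearly independent roots, so it has no fixed vectors. A nonzero $p_\nu$ is an eigenvector of it with eigenvalue $e^{2\pi i\nu}$. Hence $\nu\notin\mathbb Z$. Some basic invariant $I_j$ does not vanish at $p_\nu$, and therefore $d_j\nu\in\mathbb Z$. Let $\nu(\al)$ be the leading exponent of the root $\al$. By (\ref{deg}) the function $k$ has no zeros over $\lm=\infty$, so $\nu(\al)\geq0$. It follows that
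$$
\nu(\al)\geq1/h\qquad\mbox{for all }\al\in\Phi .
$$
All poles of $k$ lie over $\lm=\infty$, so (\ref{deg}) also gives $\sum_\al\nu(\al)=n$. There are $nh$ roots. Hence $\nu(\al)=1/h$ for all $\al$.

Each $I_j(p)$ is thus an entire function of $\lm$ of growth $O(\lm^{d_j/h})$. So $I_1(p),\dots,I_{n-1}(p)$ do not depend on $\lm$, while $I_n(p)$ is linear in $\lm$ and nonconstant. Write $\pal_\lm I_n(p)=-\phi(u)^h$. Then $e(\phi)=0$, and $\bp=p/\phi$ satisfies (\ref{cox}) for some functions $w_j(u)$. The $u_i$ are recovered from $w$ as the values of $\lm$ at which $\bp$ meets a mirror. So $u\mapsto w$ identifies $M$ locally with the orbit space, preserving the canonical coordinates.

For $n=1$ the equation $e(\phi)=0$ says that $\phi$ is constant. For $n\geq2$ the function $J=(\bp,\bp)$ does not depend on $\lm$, and
$$
(dp,dp)=\phi^2(d\bp,d\bp)+d\phi\cdot d(\phi J).
$$
By (\ref{metric}), and by the same formula for the orbit space, both $(dp,dp)$ and $(d\bp,d\bp)$ tend to zero as $\lm\to\infty$. Hence $d\phi\cdot d(\phi J)=0$, and either $\phi$ or $\phi J$ is constant. So $g_\lm$ is a constant multiple of $g^W_\lm$ or of $J^2g^W_\lm$.

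Finally, by (\ref{norm}) the central invariants are inversely proportional to the squared lengths of the corresponding roots. After constant rescalings of the operators and of $\epsilon$, our pencil therefore has the same leading term and central invariants as the Drinfeld--Sokolov pencil of $\mathfrak g$ or its inversion. The uniqueness theorem of \cite{LZ05,DLZ06} gives (c).\epf

Irreducibility cannot be dropped. The nonlinear Schr\"odinger pencil has finite order, with $n=2$ and $\Phi=A_1$.

\section{Summation over all genera}

\subsection{Periods and phase factors}

Let $v$ be a point of a Frobenius manifold with distinct canonical coordinates $u_i$. As in \cite{DZ}, $\langle\ ,\ \rangle$ is the metric, $e=\pal_1$ the unity, $\mathcal U$ the multiplication by the Euler vector field and $\mathcal V$ the skew-symmetric grading operator. Let $R_i(z)=\sum R_{i,m}z^m\in T_vM[[z]]$ be the columns of Givental's matrix \cite{G01}. Here $R_{i,0}$ is the $i$-th normalized idempotent and
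$$
(\mathcal U-u_i)R_{i,m+1}+(m+\mathcal V)R_{i,m}=0,\qquad\langle R_i(z),R_j(-z)\rangle=\delta_{ij}.
$$
Put $\lm=u_i+\zeta^2/2$ and $\pi_p(\zeta)=2\zeta^{2p+1}/(2p+1)!!$, so that $\pal_\lm\pi_p=\pi_{p-1}$. The series
$$
\Pi_i^{(q)}=\sum_{m\geq0}(-1)^mR_{i,m}\,\pi_{m+q}(\zeta),\qquad q\geq-1,
$$
satisfy $\pal_\lm\Pi_i^{(q+1)}=\Pi_i^{(q)}$ and the Fuchsian systems
\begin{equation}\label{fuchs}
(\lm-\mathcal U)\,\pal_\lm\Pi^{(q)}=\big(q+\tfrac12-\mathcal V\big)\Pi^{(q)} .
\end{equation}
Hence they converge near $\zeta=0$. The monodromy of these systems is generated by reflections determined by the Stokes matrix $S$. The Gram matrix of the reflection vectors is $S+S^T$ \cite{D96}.

For the times ${\bf t}=(t_0,t_1,\dots)$, where $t_q=t^{\al,q}\pal_\al$, define
\begin{equation}\label{xi}
\xi_i(\zeta;{\bf t})=\sum_{q\geq0}\big\langle\Pi_i^{(q)}(\zeta),t_q\big\rangle .
\end{equation}
The coefficient of $x=t^{1,0}$ in $\xi_i$ is the period $k_i=\langle\Pi_i^{(0)},e\rangle$, whose gradient is $-\Pi_i^{(-1)}$. It is a local coordinate at $\zeta=0$. With $\lm'=u_j+\zeta'^2/2$, define
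\begin{equation}\label{phase}
A_{ij}(\zeta,\zeta')=\exp\int_{u_i}^\lm\frac{\big\langle\Pi_i^{(-1)}(\lm),(\frac12-\mathcal V)\Pi_j^{(0)}(\lm')\big\rangle}{\lm-\lm'}\,d\lm .
\end{equation}
We also need the coefficients of
$$
\sum B^{ij}_{pq}z^pz'^q=\frac{\delta_{ij}-\langle R_i(-z),R_j(-z')\rangle}{z+z'}.
$$
The next lemma is a version of the computations in \cite{G03,M}.

\begin{lemma}\label{G}
The series $G_{ij}=\sum B^{ij}_{pq}\pi_p(\zeta)\pi_q(\zeta')$ converges near the origin, and
$$
A_{ij}=\left(\frac{\zeta-\zeta'}{\zeta+\zeta'}\right)^{2\delta_{ij}}e^{G_{ij}} .
$$
\end{lemma}

\pf Write $Y=\Pi_i^{(-1)}(\zeta)$, $Y'=\Pi_j^{(-1)}(\zeta')$ and $D=\pal_\lm+\pal_{\lm'}$. The definition of $B$ gives
$$
DG_{ij}=\frac{4\delta_{ij}}{\zeta\zeta'}-\langle Y,Y'\rangle .
$$
By (\ref{fuchs}) the numerator in (\ref{phase}) is $Z=\langle Y,(\lm'-\mathcal U)Y'\rangle$, and $DZ=-(\lm-\lm')\pal_\lm\langle Y,Y'\rangle$. For $i=j$ it follows that $Z$ is constant on $\zeta=\zeta'$, and its value is $2$. The function $\zeta Z$ is holomorphic, even in $\zeta$ and odd in $\zeta'$. Therefore
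$$
\tilde G=\int_0^\zeta\frac{\zeta Z-2\delta_{ij}\zeta'}{\lm-\lm'}\,d\zeta=\log A_{ij}-2\delta_{ij}\log\frac{\zeta'-\zeta}{\zeta'+\zeta}
$$
is holomorphic at the origin and odd in both variables. The formulas above give $\pal_\lm D(\tilde G-G_{ij})=0$. Both $\pal_\lm$ and $D$ are injective on Laurent series odd in $\zeta$, as one sees from the lowest power of $\zeta$. Hence $G_{ij}=\tilde G$.\epf

\subsection{From KdV to an arbitrary DZ hierarchy}

We center the flat coordinates at $v$ and normalize the calibration at $v$. Other calibrations differ by a constant triangular change of the times and a quadratic term in $\log\tau$. A {\it tau-function} of the DZ hierarchy is a solution of
\begin{equation}\label{tau}
\frac{\pal^2\log\tau}{\pal t^{\al,p}\pal t^{\beta,q}}=\Omega_{\al,p;\beta,q}(w,w_x,\dots),\qquad w_\al=\frac{\pal^2\log\tau}{\pal x\,\pal t^{\al,0}},
\end{equation}
where the $\Omega$'s are the two-point differential series of the hierarchy. The flows are $\pal w_\al/\pal t^{\beta,q}=\pal_x\Omega_{\al,0;\beta,q}$. The parameter $\epsilon$ is restored by ${\bf t}\mapsto{\bf t}/\epsilon$.

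For a function $F$ of $n$ sets of KdV times $T^i(z)=\sum T^i_pz^p$ put
\begin{equation}\label{giv}
(\mathsf GF)({\bf t})=\exp\Big(\frac12\sum B^{ij}_{pq}\frac{\pal^2}{\pal T^i_p\pal T^j_q}\Big)F\ \Big|_{T^i(z)=\langle R_i(-z),\,t(z)\rangle},
\end{equation}
where $t(z)=\sum t_qz^q$. We use the following known fact \cite{G01,BPS}; see also \cite[Section 2]{DLYZ}. Take for $F$ the product of $n$ Witten--Kontsevich tau-functions, insert $\epsilon^2$ in the exponent of (\ref{giv}), and use the shifted substitution $T^i(z)=z+\langle R_i(-z),t(z)-ze\rangle$. The result is the total ancestor potential $\mathcal A$, and it is a tau-function of the DZ hierarchy.

\begin{lemma}\label{transfer}
Let $\tau_1,\dots,\tau_n$ be arbitrary formal KdV tau-functions with $\tau_i(0)\neq0$. Then
\begin{equation}\label{taus}
\tau({\bf t};s)=\mathsf G\prod_{i=1}^n\tau_i(sT^i_0,s^3T^i_1,s^5T^i_2,\dots)\in\C[{\bf t}][[s]]
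\end{equation}
satisfies (\ref{tau}). Only finitely many terms of $\Omega_{\al,p;\beta,q}$ contribute to each power of $s$.
\end{lemma}

\pf Use the multi-indices $A=(i,p)$. Let $\mathcal R$ be the ring of power series in variables $\mathsf f_A$ of weight $2p+1$ and $\mathsf u_{i,m}$ of weight $m+2$. They stand for the first derivatives of $\log\tau_i$ and for the jets of the $i$-th KdV field. Let $D_A$ be the commuting derivations that act on $\mathsf u_{i,m}$ by the KdV flows and satisfy $D_A\mathsf f_{A'}=\Omega^{\rm KdV}_{AA'}(\mathsf u)$. They raise the weight, and they commute with all $\pal/\pal\mathsf f_{A'}$. Define
$$
e^{\mathcal F}=\exp\Big(\frac12\sum B^{AA'}(D_A+\mathsf f_A)(D_{A'}+\mathsf f_{A'})\Big)1,\qquad\mathcal G_{AA'}=\Omega^{\rm KdV}_{AA'}+D_AD_{A'}\mathcal F .
$$
For any KdV tau-functions, the $\mathcal G_{AA'}$ evaluate to the second derivatives in $T$ of the logarithm of (\ref{giv}).

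Consider the derivations
$$
\mathcal N^A=\frac{\pal}{\pal\mathsf f_A}-\sum_{A'}B^{AA'}D_{A'},
$$
and let $\mathcal I\subset\mathcal R$ be their common kernel. It is a closed subring stable under all $D_A$. The definition of $\mathcal F$ gives $\mathcal N^A\mathcal F=\sum B^{AA'}\mathsf f_{A'}$. Since $D_A\Omega^{\rm KdV}_{A'A''}$ is totally symmetric, every $\mathcal G_{A'A''}$ lies in $\mathcal I$. The operator $\pal/\pal\mathsf f_A$ lowers the weight and $D_{A'}$ raises it. Hence the lowest weight part of an element of $\mathcal I$ is a polynomial in the $\mathsf u_{i,m}$ alone.

The derivative in $t^{\al,q}$ corresponds to $\sum_{i,m}(-1)^m\langle R_{i,m},\pal_\al\rangle D_{i,m+q}$. So the jets of $w$ are represented by elements of $\mathcal I$ of the form
$$
\pal_x^mw_\al=\sum_i\langle R_{i,0},\pal_\al\rangle\langle R_{i,0},e\rangle^{m+1}\,\mathsf u_{i,m}+\mbox{terms of higher weight}.
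$$
The matrix in this formula is invertible. By successive subtraction of lowest weight parts, every element of $\mathcal I$ is a power series in the jets of $w$. Thus equations of the form (\ref{tau}) hold identically in $\mathcal R$, with some series $\tilde\Omega$ in place of $\Omega$. In particular they hold for (\ref{taus}), where a term of weight $d$ is $O(s^d)$.

It remains to show that $\tilde\Omega=\Omega$. Evaluate the identities on the Witten--Kontsevich functions that define $\mathcal A$, with $D_A=\epsilon\,\pal/\pal T_A$. This is legitimate. Give $\epsilon$ and the times order one. By the dimension constraint, the genus $g$ part of $\mathsf f_{i,p}$ is divisible by $\epsilon^{2g-1}(T^i_0)^{\max(0,p+2-3g)}$, and $T^i_0$ vanishes at ${\bf t}=0$. Also $\mathsf u_{i,m}$ has order at least $\max(1,m)$. So the order of each generator is at least a third of its weight. Consequently $\tilde\Omega-\Omega$ vanishes on the solution given by $\mathcal A$. At $\epsilon=0$ the jets of this solution are $\pal_x^mw=\delta_{m,1}e+t_m+O({\bf t}^2)$, so they are independent. Induction on the differential degree gives $\tilde\Omega=\Omega$.\epf

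\subsection{Analytic tau-functions and solitons}

Put $X_p=\sqrt{2p+1}\,T_p/(2p+1)!!$. The Fock space consists of the series $\sum a_{\bf m}X^{\bf m}$ with $\sum|a_{\bf m}|^2{\bf m}!<\infty$. It contains the tau-functions of the Hilbert--Schmidt Grassmannian \cite{PS}, and so, after a rescaling of the times, all KdV tau-functions of the Segal--Wilson class \cite{SW}.

\begin{theorem}\label{analytic}
1) There is $s_0>0$, depending only on $v$, with the following property. If $\tau_1,\dots,\tau_n$ lie in the Fock space, then (\ref{taus}) converges for $|s|<s_0$ to an entire function of any finite set of times.

\noindent 2) For indices $i_a$, generic $\zeta_a$ and generic amplitudes $\gamma_a$, put $\xi_a=\xi_{i_a}(s\zeta_a;{\bf t})$ and $A_{ab}=A_{i_ai_b}(s\zeta_a,s\zeta_b)$. Then
\begin{equation}\label{sol}
\tau=\sum_{I\subset\{1,\dots,N\}}\ \prod_{a\in I}\gamma_ae^{\xi_a}\prod_{a<b\in I}A_{ab}
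\end{equation}
is a tau-function in the sense of Lemma \ref{transfer}.
\end{theorem}

\pf The series (\ref{taus}) is the bilinear Fock pairing of $\prod\tau_i$ with the Gaussian
$$
\exp\Big(\frac12\sum\mathsf B_{AA'}X_AX_{A'}+\sum\mathsf b_AX_A\Big),
$$
where
$$
\mathsf B^{ij}_{pq}=s^{2p+2q+2}\frac{\sqrt{(2p+1)(2q+1)}\,B^{ij}_{pq}}{(2p+1)!!\,(2q+1)!!},\qquad\mathsf b^i_p=s^{2p+1}\frac{\sqrt{2p+1}\,T^i_p({\bf t})}{(2p+1)!!}.
$$
Up to the square roots and constant factors, these are the Taylor coefficients of $G_{ij}(s\zeta,s\zeta')$ and $\xi_i(s\zeta;{\bf t})$. The radius of convergence of $\Pi^{(q)}_i$ does not depend on $q$. By Lemma \ref{G}, for small $|s|$ the matrix $\mathsf B$ has Hilbert--Schmidt norm less than one and $\mathsf b$ is square summable. Such a Gaussian belongs to the Fock space and depends holomorphically on $(\mathsf B,\mathsf b)$. This proves 1).

Take for $\tau_i$ the KdV multi-soliton formed from the indices $a$ with $i_a=i$. It has the form (\ref{sol}) with the exponents $\sum_p\pi_p(\zeta_a)T_p$ and the factors $(\zeta_a-\zeta_b)^2/(\zeta_a+\zeta_b)^2$. The operator in (\ref{giv}) multiplies the term labelled by $I$ by $\exp\frac12\sum_{a,b\in I}G_{i_ai_b}(s\zeta_a,s\zeta_b)$. The substitution turns the exponents into $\xi_a$. The diagonal terms are absorbed into the amplitudes, which may be power series in $s$. Lemma \ref{G} gives 2).\epf

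\begin{exam}
{\rm For ${\bf CP}^1$ at the origin, the branch at $u_1=2$ is $\lm=2\cosh(k/2)$, $\Pi^{(0)}=2\sinh(k/2)\pal_1+k\pal_2$. Formula (\ref{phase}) gives
$$
A=\frac{\sinh^2\big((k-k')/4\big)}{\sinh^2\big((k+k')/4\big)}.
$$
These are the dispersion law and the phase shift of the Toda lattice. For ${\bf CP}^2$, at a point of the small quantum cohomology, (\ref{fuchs}) is a hypergeometric system of rank three. Then (\ref{sol}) gives the solitons of the ${\bf CP}^2$ hierarchy.}
\end{exam}

\subsection{The equations in all genera}

Let $\Omega=\Omega_{\al,p;\beta,q}$. Its {\it $N$-th symbol} $\Omega^{(N)}(k_1,\dots,k_N)(z_1,\dots,z_N)$ is the coefficient of $\sigma_1\cdots\sigma_N$ in the value of $\Omega$ on $w=\sum\sigma_az_ae^{k_ax}$ at $x=0$. It is multilinear in $z_a\in T_vM$ and is a formal series in the $k_a$. Its part of degree $2g$ is the genus $g$ contribution. The symbols determine the hierarchy.

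For a finite set $I$ of waves put $k_I=\sum_{a\in I}k_a$, $\xi_I=\sum_{a\in I}\xi_a$ and
$$
C_I=\sum_{\Gamma}\prod_{\{a,b\}\in\Gamma}(A_{ab}-1),\qquad w_I=k_I\,C_I\sum_{a\in I}\Pi^{(0)}_{i_a}(\zeta_a).
$$
Here $\Gamma$ runs over the connected graphs with vertex set $I$.

\begin{theorem}\label{summation}
For every $I$,
\begin{equation}\label{sum}
\sum_{I=I_1\sqcup\dots\sqcup I_r}\Omega^{(r)}(k_{I_1},\dots,k_{I_r})(w_{I_1},\dots,w_{I_r})=C_I\,\frac{\pal\xi_I}{\pal t^{\al,p}}\frac{\pal\xi_I}{\pal t^{\beta,q}},
\end{equation}
where the sum is over unordered partitions. These relations determine each $\Omega^{(N)}$ in finitely many steps. There is $\rho>0$, depending only on $v$, such that all symbols are holomorphic for $|k_1|+\dots+|k_N|<\rho$.
\end{theorem}

\pf Modulo the squares of the amplitudes, the logarithm of (\ref{sol}) is $\sum_{I\neq\emptyset}C_Ie^{\xi_I}\prod_{a\in I}\gamma_a$. The coefficient of $\prod_{a\in I}\gamma_a$ in (\ref{tau}) is (\ref{sum}).

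Choose $\rho$ so that three conditions hold on the disc $|k|<\rho$. First, each $k_i(\zeta)$ has a holomorphic inverse. Second, the $G_{ij}$ and $\Pi^{(q)}_i$ are holomorphic. Third, the $n$ vectors $\Pi_i^{(0)}/k$ are linearly independent.

For $|I|=N$, the partition into singletons contributes $\Omega^{(N)}$ evaluated on the vectors $k_a\Pi^{(0)}_{i_a}$. All other terms contain lower symbols. Varying the $i_a$, we can therefore solve (\ref{sum}) for $\Omega^{(N)}$. We have $\sum_j|k_{I_j}|\leq\sum_a|k_a|$, and $A_{ab}$ has poles only on $k_a+k_b=0$. By induction, the product of $\Omega^{(N)}$ with a monomial in the linear forms $k_a$, $k_a+k_b$ is holomorphic in the stated domain. Since $\Omega^{(N)}$ is a formal power series, this product is divisible by the monomial at the origin. Each of the hyperplanes passes through the origin and meets the convex domain in a connected set. So the quotient is holomorphic throughout the domain.\epf

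This completes the proof of Theorem C.

\subsection{Topological hierarchies of finite order}

Call a Stokes matrix {\it indecomposable} if the graph of the nonzero entries of $S+S^T$ is connected.

\begin{theorem}\label{ade}
Let a semisimple Frobenius manifold have an indecomposable Stokes matrix. Its DZ hierarchy is Miura equivalent to a hierarchy of finite order if and only if the manifold is locally isomorphic, up to rescaling, to the orbit space of a Weyl group of type $A$, $D$ or $E$ or, for $n\geq2$, to its inversion.
\end{theorem}

\pf The DZ pencil is exact with $c_i=1/24$ \cite{LWZ}. Its flows $X_{\beta,q}$ are finite linear combinations of the flows $\pal/\pal t^{\al,p}$. They span all these flows if $\mathcal V$ has no half-integer eigenvalues \cite{DZ}.

The ADE orbit spaces and their inversions have no such eigenvalues. For ADE all roots have the same length. By the uniqueness theorem and Lemma \ref{inv}, the DZ pencils are then equivalent to the Drinfeld--Sokolov pencils and their inversions. This proves sufficiency.

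Conversely, let all flows be of finite order. We show that the monodromy is irreducible. By (\ref{sol}) with $N=1$, the components of $\Pi_i^{(q)}$, $q\geq0$, are eigenvalues of the symbols of the linearized flows. So they are algebraic functions of $k_i$, and by Section 3.1 also of $\lm$.

For large $q$ the solutions $\Pi_1^{(q)},\dots,\Pi_n^{(q)}$ of (\ref{fuchs}) form a basis. Indeed, the constant pairing $\langle Y,(\lm-\mathcal U)\Pi\rangle$ identifies the dual space with the solutions of $(\lm-\mathcal U)\pal_\lm Y=-(q+\frac32+\mathcal V)Y$. A solution $Y$ that annihilates every $\Pi_i^{(q)}$ is holomorphic at every $u_i$. It is then entire and tends to zero at infinity, so it vanishes.

The monodromy group of (\ref{fuchs}) is therefore finite. It has no invariants, because each $\Pi^{(q)}_i$ changes sign around $u_i$ and so has average zero. Hence (\ref{fuchs}) has no polynomial solutions, and $\pal_\lm^{q+1}$ is injective on its solutions. Thus the gradients of $k_1,\dots,k_n$ are linearly independent. By Theorem \ref{roots}, $\Phi$ is a root system of rank $n$. It is irreducible because $S$ is indecomposable.

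Theorem B now applies. All roots have squared length $2$ by (\ref{norm}), so $\mathfrak g$ is simply laced. The canonical coordinates and the metric $g_1$ determine the Frobenius structure.\epf

\section{Conclusions}

The formal classification of semisimple pencils has functional parameters. We have shown that, for exact pencils with nonzero central invariants and irreducible monodromy, the requirement of finite order removes them all. What is left is the list of simple Lie algebras, each with at most two pencils. For the topological hierarchies this confirms the ADE expectation of \cite{DZ} without any polynomiality in $u$, once the inversions are added. The other DZ hierarchies are not differential equations, but their multilinear terms are convergent Fourier multipliers and they have explicit solitons.

Several problems are not solved here. Theorem A applies to pencils that are not exact or have reducible monodromy, but we have not listed those of finite order. Our arguments say nothing when a central invariant vanishes. Finally, the Witten--Kontsevich tau-function is not of the Segal--Wilson class. To reach the Gromov--Witten potential itself, one would have to extend the construction of Section 4 from small discs around the points $u_i$ to rays going to infinity.

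\end{document}
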